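\documentclass[12pt]{amsart}

\usepackage{enumerate}
\usepackage{a4wide}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}
\newtheorem*{theoremC}{Theorem C}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Oct}{\mathbb{O}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\g}[1]{\mathfrak{#1}}
\newcommand{\SO}{\mathsf{SO}}
\newcommand{\Or}{\mathsf{O}}
\newcommand{\Cl}{\mathsf{Cl}}
\DeclareMathOperator{\Id}{Id}

\begin{document}
\title[Octonionic products and singular Riemannian foliations]{Octonionic products and inhomogeneous singular Riemannian foliations of spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct singular Riemannian foliations of round spheres that cannot be obtained from homogeneous and Clifford foliations by joins, compositions and isometric quotients. We also determine all foliations of spheres with the same leaf spaces as these examples, by classifying the multilinear orthogonal multiplications in dimension eight.
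\end{abstract}

\maketitle

\section{Introduction}

The orbits of a compact group of isometries lie at constant distance from each other. Much of the geometry of isometric actions follows from this fact alone, and singular Riemannian foliations are the decompositions of a manifold into submanifolds that retain it. The foliations of round spheres have a special place in the theory. They describe an arbitrary singular Riemannian foliation in the directions normal to a leaf, just as orthogonal representations describe an action near an orbit. It is therefore a basic problem to find all of them, and in particular those that are not homogeneous, that is, not formed by the orbits of a group of isometries. In this article, \emph{foliation} means singular Riemannian foliation with compact leaves.

This problem has been solved in several cases. If all leaves have the same dimension, the only inhomogeneous example is the Hopf fibration $\Sph^{15}\to\Sph^8$, by work of Gromoll and Grove~\cite{GG88}, Wilking~\cite{Wi01}, and Lytchak and Wilking~\cite{LW16}. Foliations of codimension one are families of isoparametric hypersurfaces. Their classification, completed by Chi~\cite{Ch20}, shows that the inhomogeneous ones are among those that Ferus, Karcher and M\"unzner~\cite{FKM81} built from Clifford modules. Irreducible isoparametric foliations of higher codimension are homogeneous by a theorem of Thorbergsson~\cite{Th91}. For related work on the other compact symmetric spaces of rank one, see~\cite{DK24,DMR26}.

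In 2014, Radeschi~\cite{Ra14} found a common source for all these inhomogeneous examples. A Clifford system defines a quadratic map from a sphere to a disc, whose fibers form a \emph{Clifford foliation}. Any foliation of the boundary of the disc can be pulled back by this map, and the result is called a \emph{composed foliation}. Gorodski and Radeschi~\cite{GR16} decided which of these are homogeneous. Lytchak and Radeschi~\cite{LR18} showed that every foliation of a sphere is defined by polynomials, and Mendes and Radeschi characterized the algebras of polynomials that arise from equidistant decompositions~\cite{MR20b,MR23}. They also proved that a foliation whose algebra is generated in degree two is a join of homogeneous and Clifford foliations~\cite{MR20a}.

To our knowledge, every foliation of a sphere described so far is obtained from foliations by points through three operations: joins, composition with a Clifford foliation, and quotients by groups of isometries of the leaf space (see~\S\ref{subsec:known}). The works just mentioned leave open whether there are any others, and already whether every indecomposable foliation of a sphere is homogeneous or composed. Our purpose is to show that there are others. The first one lives on $\Sph^{23}$ and is defined by polynomials of degree at most three.
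\medskip

We begin with a result of multilinear algebra. Let $V_1,\dots,V_k$ and $W$ be Euclidean spaces of dimension $8$. An \emph{orthogonal multiplication of degree $k$} is a multilinear map $f\colon V_1\times\dots\times V_k\to W$ such that
\[
|f(x_1,\dots,x_k)|=|x_1|\cdots|x_k|.
\]
Two of them are \emph{equivalent} if they differ by a permutation of the variables and by linear isometries of the spaces $V_i$ and $W$.

The octonions $\Oct$ provide examples. A \emph{bracketing} $\beta$ of $k$ letters is a way of inserting parentheses in the word $x_1\cdots x_k$ so that it can be evaluated by multiplying two factors at a time. We denote the resulting product by $f_\beta\colon\Oct^k\to\Oct$, and the mirror image of $\beta$ by $\beta^{\rm op}$. Thus $(x_1x_2)x_3$ and $x_1(x_2x_3)$ are mirror images of each other. The number of bracketings of $k$ letters is the Catalan number $c_{k-1}$, where $c_n=\frac{1}{n+1}\binom{2n}{n}$.

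\begin{theoremA}
Every orthogonal multiplication of degree $k\geq2$ in dimension $8$ is equivalent to some $f_\beta$. Moreover, $f_\beta$ and $f_\gamma$ are equivalent if and only if $\gamma\in\{\beta,\beta^{\rm op}\}$. Hence the set $\mathcal{M}_k$ of equivalence classes has $c_{k-1}/2$ elements if $k$ is odd, and $(c_{k-1}+c_{k/2-1})/2$ elements if $k$ is even:
\[
\begin{array}{c|ccccccc}
k&2&3&4&5&6&7&8\\ \hline
\#\mathcal{M}_k&1&1&3&7&22&66&217
\end{array}
\]
\end{theoremA}

The case $k=2$ is Hurwitz's theorem, and the case $k=3$ is due to McCrimmon~\cite{Mc83}. We use both. We are not aware of an earlier classification for $k\geq4$. Multilinear orthogonal multiplications were used by Baird and Ou~\cite{BO97} to construct harmonic maps and morphisms.

Our approach has a feature in common with the one by which D\'iaz-Ramos, Dom\'inguez-V\'azquez and Rodr\'iguez-V\'azquez~\cite{DDR21} found inhomogeneous hypersurfaces with constant principal curvatures in quaternionic hyperbolic spaces. They factorize a subspace into irreducible modules over the Clifford algebra $\Cl(3)$. These modules come in two types, which the metric invariants of the problem do not distinguish, and by mixing the types they obtain non-congruent objects with equal invariants. We work with $\Cl(7)$, whose irreducible modules also come in two types, and instead of direct sums we have substitution of one multiplication into another. An orthogonal multiplication factorizes into $k-1$ such modules (Proposition~\ref{prop:factorization}), and the type of each one records the order of two factors in an octonionic product (Lemma~\ref{lemma:type}).
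\medskip

We now turn to geometry. Let $\F_\beta$ be the decomposition of $\Sph^{8k-1}\subset\Oct^k$ into the level sets of
\[
(x_1,\dots,x_k)\longmapsto\bigl(|x_1|^2,\dots,|x_k|^2,\,f_\beta(x_1,\dots,x_k)\bigr).
\]
Let $\Sph^{k-1}_+$ be the set of unit vectors $(s_1,\dots,s_k)\in\R^k$ with positive entries, and let $X_k$ be the metric completion of the warped product
\[
\Bigl(\Sph^{k-1}_+\times\Sph^7,\ g_{\Sph^{k-1}}+\bigl(s_1^{-2}+\dots+s_k^{-2}\bigr)^{-1}g_{\Sph^7}\Bigr).
\]
For $k=2$ we recover the octonionic Hopf fibration and its base, the sphere $\Sph^8$ of radius $1/2$.

\begin{theoremB}
Let $k\geq3$. For each bracketing $\beta$ of $k$ letters, $\F_\beta$ is a singular Riemannian foliation of $\Sph^{8k-1}$. Its principal leaves are diffeomorphic to $(\Sph^7)^{k-1}$, and its leaf space is isometric to $X_k$. The assignment $f_\beta\mapsto\F_\beta$ induces a bijection between $\mathcal{M}_k$ and the set of congruence classes of foliations of unit spheres, of any dimension, with leaf space isometric to~$X_k$.
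\end{theoremB}

We say that a foliation $\F'$ \emph{refines} $\F$ if each leaf of $\F'$ lies in a leaf of $\F$. The next result answers the question raised above.

\begin{theoremC}
Let $\beta$ be a bracketing of $k\geq3$ letters. Then:
\begin{enumerate}[{\rm (i)}]
\item $\F_\beta$ is indecomposable.
\item No Clifford foliation of $\Sph^{8k-1}$ refines $\F_\beta$.
\item If a foliation $\F'$ refines $\F_\beta$, then no non-trivial one-parameter group of isometries of $\Sph^{8k-1}/\F'$ preserves each fiber of the projection $\Sph^{8k-1}/\F'\to\Sph^{8k-1}/\F_\beta$.
\end{enumerate}
In particular, $\F_\beta$ is neither homogeneous nor composed, and it cannot be obtained from homogeneous and Clifford foliations by any finite sequence of joins, compositions and isometric quotients.
\end{theoremC}

By Theorems~B and~C, the spaces $X_k$, $k\geq 3$, are not leaf spaces of any foliation obtained by these operations either. We point out that each summand of $\Oct^k$ is a union of leaves, so $\F_\beta$ is analogous to a reducible representation that is not a product. We do not know whether a foliation with no proper subspace of this kind must be homogeneous or composed.

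The plan of the article is the following. Section~\ref{sec:prelim} collects what we need about foliations (\S\ref{subsec:foliations}), their known constructions (\S\ref{subsec:known}) and Clifford modules (\S\ref{subsec:clifford}). In Section~\ref{sec:factorization} we factorize orthogonal multiplications and compare different bracketings. The foliations $\F_\beta$ are constructed in Section~\ref{sec:construction}, and Theorem~C is proved in Section~\ref{sec:inhomogeneous}. These two sections do not depend on Section~\ref{sec:factorization}. The proofs of Theorems~A and~B are completed in Section~\ref{sec:proofs}.

\section{Preliminaries}\label{sec:prelim}

In this section we fix notation and recall some known results. Our general references are~\cite{Mo88} for foliations and~\cite{Ha90} for octonions and Clifford modules. The adjoint of a linear map $A$ between Euclidean spaces is denoted by $A^*$.

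\subsection{Singular Riemannian foliations of spheres}\label{subsec:foliations}\hfill

A \emph{foliation} of a Riemannian manifold is, for us, a partition into compact connected submanifolds, called leaves, such that:
\begin{enumerate}[{\rm (F1)}]
\item every vector tangent to a leaf extends to a smooth vector field tangent to all leaves;
\item a geodesic that is orthogonal to the leaves at one point is so at all of its points.
\end{enumerate}
A foliation $\F$ of the unit sphere $\Sph(V)$ of a Euclidean space $V$ extends by homotheties to a foliation of $V$ with $\{0\}$ as a leaf. Conversely, every foliation of $V$ that is invariant under positive homotheties restricts to $\Sph(V)$. We use the same symbol for both. The leaves are equidistant, so the leaf spaces are metric spaces, and $V/\F$ is the Euclidean cone over $\Sph(V)/\F$. A subset is \emph{saturated} if it is a union of leaves. A function is \emph{basic} if it is constant on leaves.

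\begin{theorem}[Lytchak and Radeschi \cite{LR18}]\label{th:LR}
For any foliation of $\Sph(V)$, the basic polynomials on $V$ separate the leaves.
\end{theorem}

A leaf is \emph{principal} if each nearby leaf meets a small normal disc in exactly one point. The principal leaves fill an open dense subset of $V$. Its image in $V/\F$ is a smooth Riemannian manifold, over which the projection is a proper Riemannian submersion. It is well known that this image is determined by the metric.

\begin{lemma}\label{lemma:principal}
A leaf $L$ is principal if and only if $V/\F$ is locally isometric to a Riemannian manifold around the corresponding point $y$.
\end{lemma}

\begin{proof}
Only the sufficiency needs a proof. Let $p\in L$, and let $p+\xi$ be a point of the normal disc at $p$, with $\delta=|\xi|$ small. Its image $y^+$ is at distance $\delta$ from $y$. Prolonging the geodesic from $y^+$ to $y$, we find $y^-$ with $d(y^-,y)=\delta$ and $d(y^-,y^+)=2\delta$. Choose $q$ over $y^-$ with $|q-p|=\delta$. Then $|p+\xi-q|\geq2\delta$, which forces $\xi=p-q$. Hence $\xi$ is determined by $y^+$.
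\end{proof}

\subsection{Known constructions of foliations}\label{subsec:known}\hfill

The three operations mentioned in the introduction are the following.
\begin{enumerate}[{\rm (1)}]
\item \emph{Joins}. Given foliations of non-zero Euclidean spaces $W_1$ and $W_2$ as above, the products of their leaves form a foliation of $W_1\oplus W_2$. Its restriction to the unit sphere is called a join. A foliation that is not a join is \emph{indecomposable}.
\item \emph{Compositions}. A Clifford system on $V$ is a family $P_0,\dots,P_m$, $m\geq1$, of anticommuting symmetric involutions. Put $\pi(x)=(\langle P_0x,x\rangle,\dots,\langle P_mx,x\rangle)$. Given a foliation $\F_0$ of $\Sph^m$, extended to $\R^{m+1}$, the connected components of the sets $\Sph(V)\cap\pi^{-1}(L)$, $L\in\F_0$, form a composed foliation~\cite{Ra14}. If the leaves of $\F_0$ are points, it is called a Clifford foliation. Thus every composed foliation is refined by a Clifford foliation.
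\item \emph{Isometric quotients}. A foliation $\F$ is an isometric quotient of $\F'$ if its leaves are the preimages of the orbits of a compact connected Lie group of isometries of $\Sph(V)/\F'$. We do not require these isometries to lift to $V$. The homogeneous foliations are the isometric quotients of the foliation by points.
\end{enumerate}

\subsection{Orthogonal multiplications and Clifford modules}\label{subsec:clifford}\hfill

Let $m\colon V_1\times V_2\to W$ be an orthogonal multiplication. As in the introduction, all the spaces involved in such a map have dimension $8$. For $u\in W$ define $M_u\colon V_1\to V_2$ by
\[
\langle M_ux,y\rangle=\langle m(x,y),u\rangle.
\]
If $x$ is a unit vector, then $u\mapsto M_ux$ is the inverse of the isometry $m(x,\cdot)$. Hence $|M_ux|=|u||x|$ for all $u$ and $x$, and $M_u^*M_v+M_v^*M_u=2\langle u,v\rangle\Id$. Fix a unit vector $w\in W$. The pairs of unit vectors with $m(x,y)=w$ form the $7$-sphere
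\[
\Sigma_w(m)=\{(x,M_wx):x\in\Sph(V_1)\}.
\]
The maps
\begin{equation}\label{eq:J}
J_u=M_w^*M_u,\qquad u\in w^\perp,
\end{equation}
are skew-symmetric and satisfy $J_u^2=-|u|^2\Id$. They turn $V_1$ into an irreducible $\Cl(7)$-module. If $J_1,\dots,J_7$ correspond to an orthonormal basis of $w^\perp$, it is a standard fact that
\begin{equation}\label{eq:basis}
\{J_a\}_{a}\cup\{J_aJ_b\}_{a<b}\ \text{ is a basis of }\g{so}(V_1),
\end{equation}
and that $J_1\cdots J_7=\pm\Id$. If $W=\Oct$, we take $w=1$ and the standard basis of $\mathop{\rm Im}\Oct$, and we call this sign the \emph{type} of $m$. It plays here the role of the sign that separates the subspaces $V_+$ and $V_-$ in~\cite{DDR21}.

By the principle of triality, for each $C\in\SO(8)$ there are $A,B\in\SO(8)$ with $C(xy)=(Ax)(By)$ for all $x,y\in\Oct$. By induction, for any bracketing $\beta$ there are $C_i\in\SO(8)$ such that
\begin{equation}\label{eq:triality}
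Cf_\beta(x_1,\dots,x_k)=f_\beta(C_1x_1,\dots,C_kx_k).
\end{equation}
In the same way, infinitesimal triality gives a linear map $c\mapsto\hat c$ from $\g{so}(8)$ to $\g{so}(8)^k\subset\g{so}(\Oct^k)$ with
\begin{equation}\label{eq:inftriality}
(df_\beta)_x(\hat cx)=cf_\beta(x).
\end{equation}

\begin{lemma}\label{lemma:type}
Let $m\colon V_1\times V_2\to\Oct$ be an orthogonal multiplication. Then there are linear isometries $A\colon V_1\to\Oct$ and $B\colon V_2\to\Oct$ such that $m(x,y)=(Ax)(By)$ or $m(x,y)=(By)(Ax)$. No $m$ admits expressions of both kinds.
\end{lemma}

\begin{proof}
By Hurwitz's theorem, $m(x,y)=C((Ax)(By))$ for certain isometries $A$, $B$, $C$. If $\det C=1$, triality absorbs $C$ into $A$ and $B$. Otherwise we write $C=C'\kappa$, where $\kappa$ is the conjugation of $\Oct$ and $\det C'=1$, and we get the second expression.

The type does not change under isometries of $V_1$ and $V_2$. For $m(x,y)=xy$ we have $M_ux=\bar xu$ and $J_ux=-ux$. For $m(x,y)=yx$ we have $M_ux=u\bar x$, and \eqref{eq:J} gives the maps $x\mapsto-xu$, which equal $-\kappa J_u\kappa$. Since $7$ is odd, the two types are opposite.
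\end{proof}

Finally, we state the real positive definite case of McCrimmon's theorem in dimension $8$.

\begin{theorem}[McCrimmon \cite{Mc83}]\label{th:mccrimmon}
Any orthogonal multiplication of degree $3$ becomes $(x_1x_2)x_3$ or $x_1(x_2x_3)$ after permuting the variables and applying linear isomorphisms to the variables and to the values.
\end{theorem}

\section{Factorization of orthogonal multiplications}\label{sec:factorization}

In this section we show that every orthogonal multiplication is built from bilinear ones. We freeze one variable, factorize the resulting map, and prove that part of the factorization does not depend on the frozen variable. A similar strategy is used in the theory of $n$-ary quasigroups~\cite{Kr08}. In our case the last step comes from the Clifford module structure~\eqref{eq:J}.

It is convenient to treat the variables and the value on an equal footing. We say that a multilinear form $\Phi\colon V_1\times\dots\times V_N\to\R$ on Euclidean spaces of dimension $8$ is \emph{orthogonal} if inserting unit vectors in all slots but one always gives a functional of norm one. If $f$ is an orthogonal multiplication, then $\langle f(x_1,\dots,x_k),x_{k+1}\rangle$ is an orthogonal form, because $f$ is a surjective isometry in each variable when the others are unit vectors. Conversely, an orthogonal form defines an orthogonal multiplication with values in any of its slots.

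Let $N\geq3$. We denote by $K_{ij}(\Phi)$ the kernel of the linear map $V_i\otimes V_j\to(\bigotimes_{l\neq i,j}V_l)^*$ induced by $\Phi$. Inserting unit vectors in all slots except $i$, $j$ and a third one, we obtain an orthogonal multiplication $m$ on $V_i\times V_j$ with $K_{ij}(\Phi)\subset\ker m$. Here $m$ is regarded as a linear map on $V_i\otimes V_j$. So $K_{ij}(\Phi)$ has codimension at least $8$. We say that $\Phi$ \emph{splits at} $\{i,j\}$ if the codimension is exactly $8$. If $\Phi$ splits at $\{1,2\}$, then $K_{12}(\Phi)=\ker m$, and therefore
\begin{equation}\label{eq:split}
\Phi(x_1,\dots,x_N)=\Phi'(m(x_1,x_2),x_3,\dots,x_N)
\end{equation}
for some multilinear form $\Phi'$. Fixing a unit vector $x_1$ shows that $\Phi'$ is orthogonal. We write $\Phi_z$ for the form obtained by inserting $z$ in the last slot of $\Phi$.

\subsection{Forms in five variables}\hfill

We first study how an infinitesimal deformation of a bilinear multiplication varies along the spheres $\Sigma_w(m)$.

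\begin{lemma}\label{lemma:gap}
Let $m\colon V_1\times V_2\to W$ be an orthogonal multiplication, $a_i\in\g{so}(V_i)$, and
\[
m'(x,y)=m(a_1x,y)+m(x,a_2y).
\]
For a unit vector $w\in W$, let $E_w(m')$ be the span of the differences of the values of $m'$ on $\Sigma_w(m)$. Then $E_w(m')\subset w^\perp$, and either $E_w(m')=0$ or $\dim E_w(m')\geq5$.
\end{lemma}

\begin{proof}
Differentiating $|m(e^{ta_1}x,e^{ta_2}y)|^2=|x|^2|y|^2$ we get
\begin{equation}\label{eq:perp}
\langle m'(x,y),m(x,y)\rangle=0,
\end{equation}
which gives the first claim. Put $\alpha=M_w^*a_2M_w-a_1\in\g{so}(V_1)$. For $u\in w^\perp$ we have
\begin{equation}\label{eq:values}
\langle m'(x,M_wx),u\rangle=\langle M_ua_1x,M_wx\rangle+\langle M_ux,a_2M_wx\rangle=\langle J_ux,\alpha x\rangle.
\end{equation}
Assume that $\dim E_w(m')\leq4$, and take an orthonormal basis of $w^\perp$ whose first three vectors are orthogonal to $E_w(m')$. By~\eqref{eq:values}, $J_c\alpha+\alpha J_c$ is a multiple of the identity for $c\in\{1,2,3\}$. According to~\eqref{eq:basis}, we can write $\alpha=\sum_a\lambda_aJ_a+\sum_{a<b}\lambda_{ab}J_aJ_b$. Then
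\[
J_c\alpha+\alpha J_c=-2\lambda_c\Id+2J_c\sum_{a<b,\ c\notin\{a,b\}}\lambda_{ab}J_aJ_b.
\]
So the last sum is a multiple of $J_c$, and by~\eqref{eq:basis} all its coefficients vanish. Every pair $\{a,b\}$ misses one of $1$, $2$, $3$. Thus $\alpha=\sum_a\lambda_aJ_a$, the right-hand side of~\eqref{eq:values} is constant on $\Sph(V_1)$ for every $u$, and $E_w(m')=0$.
\end{proof}

\begin{proposition}\label{prop:five}
Let $\Phi$ be an orthogonal form in five variables. If $\Phi_z$ splits at $\{1,2\}$ for every unit vector $z\in V_5$, then $\Phi$ splits at $\{1,2\}$ or at $\{3,4\}$.
\end{proposition}

\begin{proof}
By~\eqref{eq:split}, an orthogonal form in four variables that splits at $\{1,2\}$ can be written as $\langle m(x_1,x_2),n(x_3,x_4)\rangle$, where $m$ and $n$ are orthogonal multiplications with values in $\Oct$. By Lemma~\ref{lemma:type}, these forms make up finitely many orbits of the compact group $\Or(V_1)\times\dots\times\Or(V_4)$.

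Fix a unit vector $z$ and write $\Phi_z=\langle m,n\rangle$. Let $z'$ be a unit vector orthogonal to $z$. The curve $\cos(\theta)\Phi_z+\sin(\theta)\Phi_{z'}$ stays in one of these orbits, so $\Phi_{z'}$ is tangent to that orbit at $\Phi_z$. This means that
\begin{equation}\label{eq:tangent}
\Phi_{z'}=\langle m',n\rangle+\langle m,n'\rangle,
\end{equation}
where $m'$ and $n'$ are obtained from $m$ and $n$ as in Lemma~\ref{lemma:gap}.

Let $w\in\Oct$ be a unit vector, $(x_1,x_2)\in\Sigma_w(m)$ and $(x_3,x_4)\in\Sigma_w(n)$. Polarizing~\eqref{eq:perp} in the second variable gives $\langle m'(x_1,y),w\rangle=-\langle m(x_1,y),m'(x_1,x_2)\rangle$ for all $y\in V_2$. Hence
\[
\Phi_{z'}(x_1,y,x_3,x_4)=\langle m(x_1,y),\,n'(x_3,x_4)-m'(x_1,x_2)\rangle.
\]
As $\Phi_{z'}$ is orthogonal, we deduce that $|n'(x_3,x_4)-m'(x_1,x_2)|=1$. Thus, if $u,\tilde u$ are values of $m'$ on $\Sigma_w(m)$ and $v,\tilde v$ are values of $n'$ on $\Sigma_w(n)$, then
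\[
2\langle u-\tilde u,v-\tilde v\rangle=|u-\tilde v|^2+|\tilde u-v|^2-|u-v|^2-|\tilde u-\tilde v|^2=0.
\]
So $E_w(m')$ and $E_w(n')$ are orthogonal subspaces of the $7$-dimensional space $w^\perp$. By Lemma~\ref{lemma:gap}, one of them is zero.

The vectors $w\in\Oct$ for which $m'(x,M_wx)$ does not depend on $x\in\Sph(V_1)$ form a linear subspace, and the same holds for $n'$. We have just seen that these two subspaces cover $\Oct$. Hence one of them is all of $\Oct$. If it is the first one, then $m'=c\circ m$ for the linear map $c(w)=m'(x,M_wx)$, and by~\eqref{eq:tangent} the form $\Phi_{z'}$ vanishes on $\ker m\otimes V_3\otimes V_4$. If it is the second one, then $\Phi_{z'}$ vanishes on $V_1\otimes V_2\otimes\ker n$.

Now let $Z$ and $Z'$ be the subspaces of those $\zeta\in V_5$ such that $\Phi_\zeta$ vanishes on $\ker m\otimes V_3\otimes V_4$ and on $V_1\otimes V_2\otimes\ker n$, respectively. Both contain $z$, and their union contains $z^\perp$. Therefore $Z=V_5$ or $Z'=V_5$, which is the claim.
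\end{proof}

\subsection{The factorization}\hfill

\begin{lemma}\label{lemma:twopairs}
Every orthogonal form $\Phi$ in $N\geq4$ variables splits at two disjoint pairs.
\end{lemma}

\begin{proof}
We argue by induction on $N$. If $N=4$, then $\Phi$ splits at some pair by Theorem~\ref{th:mccrimmon}. It also splits at the complementary pair, since a linear map and its transpose have the same rank.

Let $N\geq5$. For each pair $\{i,j\}\subset\{1,\dots,N-1\}$, the condition $\operatorname{codim}K_{ij}(\Phi_z)\leq8$ is algebraic in $z\in V_N$. A real vector space is not a finite union of proper algebraic subsets. So the induction hypothesis provides two disjoint pairs, say $\{1,2\}$ and $\{3,4\}$, at which $\Phi_z$ splits for all unit vectors $z$. Insert fixed unit vectors in the slots $5,\dots,N-1$ of $\Phi$, if there are any, and call the resulting form $\Psi$. Proposition~\ref{prop:five} applies to $\Psi$, so we may assume that $\Psi$ splits at $\{1,2\}$. For each unit vector $z$ we have
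\[
K_{12}(\Phi_z)\subset K_{12}(\Psi_z)\supset K_{12}(\Psi),
\]
and the three spaces have codimension $8$. Hence $K_{12}(\Phi_z)$ is independent of $z$, and $\Phi$ splits at $\{1,2\}$.

Finally, write $\Phi$ as in~\eqref{eq:split}. By induction, $\Phi'$ splits at two disjoint pairs. One of them does not involve the first slot of $\Phi'$, and $\Phi$ splits at this pair too.
\end{proof}

\begin{proposition}\label{prop:factorization}
Every orthogonal multiplication $f$ of degree $k\geq2$ is equivalent to $f_\beta$ for some bracketing $\beta$.
\end{proposition}

\begin{proof}
The case $k=2$ is contained in Lemma~\ref{lemma:type}. If $k\geq3$, Lemma~\ref{lemma:twopairs} shows that the form associated with $f$ splits at a pair that does not involve the slot of the values. After reordering the variables, $f=f'(m(x_1,x_2),x_3,\dots,x_k)$, where $f'$ is an orthogonal multiplication of degree $k-1$. By induction we can assume that $m$ takes values in $\Oct$ and that $f'$ is a bracketed product of its variables in some order. Then Lemma~\ref{lemma:type} allows us to replace $m(x_1,x_2)$ by $x_1x_2$ or by $x_2x_1$.
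\end{proof}

\subsection{Inequivalent bracketings}\hfill

A \emph{block} of $\beta$ is the set of indices of one of the partial products formed when evaluating $f_\beta$. Singletons and $\{1,\dots,k\}$ count as blocks. We first recover the blocks from the multiplication.

\begin{lemma}\label{lemma:blocks}
A non-empty set $I\subset\{1,\dots,k\}$ is a block of $\beta$ if and only if the linear map $\bigotimes_{i\in I}\Oct\to\operatorname{Hom}(\bigotimes_{j\notin I}\Oct,\Oct)$ induced by $f_\beta$ has rank at most $8$.
\end{lemma}

\begin{proof}
If $I$ is a block, the map factors through the corresponding partial product. Suppose now that the rank is at most $8$ and that $I$ is not a block. The smallest block $B$ containing $I$ is the disjoint union of two blocks, both of which meet $I$. Choose $l\in B\setminus I$, an index $i\in I$ in the same half of $B$ as $l$, and an index $j\in I$ in the other half. Setting the remaining variables equal to $1$ we get a triple product that splits at $\{i,j\}$, and in which $x_i$ and $x_l$ are multiplied first.

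After conjugating if necessary, this says that $(xy)z$ splits at the pair of variables $\{y,z\}$ or at $\{x,z\}$. In the first case, taking $x=1$ shows that the kernel in question is that of $y\otimes z\mapsto yz$. It contains $y\otimes z-yz\otimes1$, and so $(xy)z=x(yz)$ for all $x,y,z$. In the second case we obtain $(xy)z=(xz)y$ in the same way. Both identities are false in $\Oct$.
\end{proof}

\begin{proposition}\label{prop:inequivalent}
The multiplications $f_\beta$ and $f_\gamma$ are equivalent if and only if $\gamma\in\{\beta,\beta^{\rm op}\}$.
\end{proposition}

\begin{proof}
Call an equivalence \emph{positive} if the isometry applied to the values lies in $\SO(8)$. The identity $\overline{f_\beta(x_1,\dots,x_k)}=f_{\beta^{\rm op}}(\bar x_k,\dots,\bar x_1)$ is an equivalence that is not positive. Thus it suffices to show that a positive equivalence between $f_\beta$ and $f_\gamma$ forces $\beta=\gamma$. We use induction on $k$, the case $k=1$ being trivial.

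By~\eqref{eq:triality}, there are a permutation $\rho$ and maps $A_i\in\Or(8)$ such that
\[
f_\beta(x_1,\dots,x_k)=f_\gamma(A_1x_{\rho(1)},\dots,A_kx_{\rho(k)}).
\]
Write this identity as $gh=g'h'$, displaying the last multiplication on each side. The variables of the two factors form the two maximal proper blocks. So, by Lemma~\ref{lemma:blocks}, one of $g'$, $h'$ has the same variables as $g$, and the other has the same variables as $h$. Fixing unit values of the variables of $h$, we see that the former equals $A\circ g$ for some $A\in\Or(8)$. Similarly, the latter equals $B\circ h$ with $B\in\Or(8)$. Since $g$ and $h$ are surjective and have no common variables, either $xy=(Ax)(By)$ or $xy=(By)(Ax)$ holds identically on $\Oct\times\Oct$.

The second possibility is excluded by Lemma~\ref{lemma:type}. Hence $g'=A\circ g$ and $h'=B\circ h$, with $Ax=x(B1)^{-1}$ and $By=(A1)^{-1}y$. Multiplications by unit octonions lie in $\SO(8)$, because $\Sph^7$ is connected. By induction, the left factors of $\beta$ and $\gamma$ have the same bracketing, and so do the right factors.
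\end{proof}

\section{The foliation associated with a bracketing}\label{sec:construction}

From now on we fix a bracketing $\beta$ and write $f=f_\beta$ and $V=\Oct^k=V_1\oplus\dots\oplus V_k$. We put $r_i(x)=|x_i|^2$, and $f_u=\langle f,u\rangle$ for $u\in\Oct$. We regard $\F_\beta$ as the partition of $V$ into the level sets of $(r_1,\dots,r_k,f)$, which is invariant under homotheties. For $k=1$ it is the partition into points. Let
\[
V^\circ=\{x\in V:f(x)\neq0\}=\{x\in V:x_i\neq0\text{ for all }i\}.
\]
If $p\notin V^\circ$, the level set $L_p$ through $p$ is the product of the spheres $\{|x_i|=|p_i|\}$, at least one of which is a point. If $p\in V^\circ$, the equation $f(x)=f(p)$ determines $x_k$ in terms of the other variables, and $L_p$ is a graph over a product of $k-1$ spheres of dimension $7$. In both cases $L_p$ is a compact connected submanifold.

\begin{lemma}\label{lemma:submersion}
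Endow $C^\circ=(0,\infty)^k\times\Sph^7$ with the metric
\[
ds_1^2+\dots+ds_k^2+\bigl(s_1^{-2}+\dots+s_k^{-2}\bigr)^{-1}g_{\Sph^7}.
\]
Then $\sigma(x)=(|x_1|,\dots,|x_k|,f(x)/|f(x)|)$ is a proper Riemannian submersion $V^\circ\to C^\circ$, whose fibers are the sets $L_p$. Any geodesic of $C^\circ$ whose initial velocity has a non-zero component along $\Sph^7$ is defined on all of $\R$.
\end{lemma}

\begin{proof}
In polar coordinates $x_i=s_iy_i$, the Euclidean metric is $\sum_i(ds_i^2+s_i^2g_{\Sph^7})$, and $\sigma(s,y)=(s,f(y))$. As a function of $y_i$ alone, $f$ is an isometry of $\Sph^7$. Let $v$ be tangent to $\Sph^7$ at $f(y)$, and let $v_i\in T_{y_i}\Sph^7$ correspond to $v$ under this isometry. The horizontal lift of $v$ is the shortest vector mapped to $v$. Its components are $\lambda_iv_i$, where $\lambda_i=s_i^{-2}/\sum_js_j^{-2}$. Its squared length is $\sum_is_i^2\lambda_i^2|v|^2=|v|^2/\sum_js_j^{-2}$, which proves the first claim.

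Since all $\lambda_i$ are positive, the horizontal lift $\xi$ at $p$ of a velocity as in the statement has $\xi_i\notin\R p_i$ for every $i$. Hence the line $p+\R\xi$ stays in $V^\circ$, and it projects onto the given geodesic.
\end{proof}

\begin{lemma}\label{lemma:fields}
The polynomial vector fields on $V$ that annihilate $r_1,\dots,r_k$ and $f$ span $T_pL_p$ at every $p\in V$.
\end{lemma}

\begin{proof}
Such fields are tangent to all the level sets, because their flows preserve them. We prove that they span by induction on $k$. There is nothing to do if $k=1$. Write $x=(x',x'')$ and $f(x)=g(x')h(x'')$, where $g$ and $h$ are bracketed products. Let $L'$ and $L''$ be the level sets through $p'$ and $p''$ associated with $g$ and $h$. The fields provided by the induction hypothesis annihilate $g$ and $h$, hence also $f$, and they span $T_p(L'\times L'')$. If $g(p')=h(p'')=0$, then $L_p=L'\times L''$ and we are done.

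Assume that $g(p')\neq0$. The case $h(p'')\neq0$ follows from this one by conjugation. By the description of the level sets, $\dim L_p=\dim L'+\dim L''+7$. For $c\in\g{so}(8)$ and $w\in\Oct$, let $b_c(w)$ be the endomorphism $y\mapsto\bar w((cw)y)$ of $\Oct$. It depends polynomially on $w$. It is skew-symmetric, since $\langle(cw)y,wy\rangle=\langle cw,w\rangle|y|^2=0$. Using the lifts~\eqref{eq:inftriality} for $g$ and for $h$, we define
\[
Y_c(x)=\bigl(|g|^2\,\hat cx',\ -\widehat{b_c(g)}\,x''\bigr),\qquad g=g(x').
\]
This polynomial field annihilates each $r_i$, and
\[
df(Y_c)=|g|^2(cg)h-g\bigl(\bar g((cg)h)\bigr)=0.
\]
As $c$ varies, $dg(Y_c)=|g|^2cg$ runs through the $7$-dimensional space $g^\perp$, whereas $dg$ vanishes on $T_p(L'\times L'')$. So the fields $Y_c$ supply the seven missing directions.
\end{proof}

\begin{proposition}\label{prop:foliation}
The partition $\F_\beta$ is a foliation, and $\Sph^{8k-1}/\F_\beta$ is isometric to $X_k$.
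\end{proposition}

\begin{proof}
Condition (F1) follows from Lemma~\ref{lemma:fields}. To check (F2), let $\xi$ be orthogonal to $L_p$ at $p$. If $p\notin V^\circ$, then for each $i$ either $p_i=0$ or $\xi_i\in\R p_i$. Each component of $p+t\xi$ then moves along a line through the origin. Hence $p+t\xi$ meets orthogonally all products of spheres centered at the origin, and a fortiori all leaves. If $p\in V^\circ$, Lemma~\ref{lemma:submersion} shows that $p+t\xi$ is orthogonal to the leaves for small $t$. For any field $Y$ as in Lemma~\ref{lemma:fields}, the polynomial $t\mapsto\langle Y(p+t\xi),\xi\rangle$ vanishes near $0$, and so it vanishes identically. This proves (F2).

The complement of $V^\circ$ is a finite union of subspaces of codimension $8$. Thus $V^\circ$ is dense, and its intrinsic distance is the Euclidean one. It follows from Lemma~\ref{lemma:submersion} that the distance between two leaves in $V^\circ$ equals the Riemannian distance between their images in $C^\circ$. Therefore $V/\F_\beta$ is the completion of $C^\circ$. The same argument on the unit sphere yields $X_k$.
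\end{proof}

\begin{lemma}\label{lemma:saturated}
If $k\geq3$, every linear subspace $U\subset V$ that is saturated for $\F_\beta$ is a sum of some of the $V_i$.
\end{lemma}

\begin{proof}
Changing the signs of an even number of the variables preserves each leaf, and hence $U$. For $k\geq3$, the group of these sign changes acts on $V_1,\dots,V_k$ by pairwise distinct characters. So $U=\bigoplus_i(U\cap V_i)$. Since $\Sph(V_i)$ is a leaf, each $U\cap V_i$ is $0$ or $V_i$.
\end{proof}

\section{Inhomogeneous foliations that are not composed}\label{sec:inhomogeneous}

In this section we prove Theorem~C. The main point is that the dimension of any foliation that refines $\F_\beta$ is a multiple of $7$, whereas a one-parameter group of isometries of its leaf space would allow us to increase that dimension by one. We work with distributions, so that the argument is local.

Let $\g{g}$ be the Lie algebra of vector fields on $V$ generated by the gradients $\nabla r_i$ and $\nabla f_u$. A smooth distribution $\mathcal{D}$ of constant rank on an open subset of $V^\circ$ will be called \emph{invariant} if $[Z,Y]$ is a section of $\mathcal{D}$ whenever $Z\in\g{g}$ and $Y$ is a section of $\mathcal{D}$. It is enough to check this on the generators of $\g{g}$. For example, suppose that $r_1,\dots,r_k$ and $f$ factor through a Riemannian submersion. Then their gradients are projectable, and the vertical distribution of the submersion is invariant.

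\begin{proposition}\label{prop:seven}
If $\mathcal{D}$ is an invariant distribution tangent to the leaves of $\F_\beta$, then its rank is a multiple of $7$.
\end{proposition}

\begin{proof}
Fix a point $p$ in the domain of $\mathcal{D}$. Let $\mathcal{R}\subset\operatorname{End}(V)$ be the unital associative algebra generated by the derivatives $dZ_p$ of the fields $Z\in\g{g}$ with $Z(p)=0$. For such a field we have $[Z,Y](p)=-dZ_p(Y(p))$. Hence the value at $p$ of any invariant distribution is an $\mathcal{R}$-module. By the Jordan--H\"older theorem, it suffices to find a composition series of $T_pL_p$ with factors of dimension $7$.

Evaluate $f$ by performing its $k-1$ multiplications one at a time. After $a$ steps, $\{1,\dots,k\}$ is partitioned into $k-a$ blocks. Let $\F_a$ be the product of the foliations associated with the corresponding partial products, and let $\mathcal{V}_a$ be its tangent space at $p$. On $V^\circ$, the foliation $\F_a$ is given by a Riemannian submersion through which $r_1,\dots,r_k$ and $f$ factor. Thus we have a chain of $\mathcal{R}$-modules
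\[
0=\mathcal{V}_0\subset\mathcal{V}_1\subset\dots\subset\mathcal{V}_{k-1}=T_pL_p,\qquad\dim\mathcal{V}_a=7a.
\]
We will show that each $\mathcal{V}_a/\mathcal{V}_{a-1}$ is irreducible.

Let $g$ and $h$ be the partial products that are multiplied in step $a$. Choose a variable $x_i$ of $g$ and a variable $x_j$ of $h$, and put
\[
\Sigma=\{x\in L_p:x_l=p_l\text{ for all }l\neq i,j\}.
\]
With the other variables frozen at these values, $f=\mu\,m(x_i,x_j)$ for a constant $\mu>0$ and an orthogonal multiplication $m$. Let $w=f(p)/|f(p)|$ and $\nu=|p_j|/|p_i|$. In the notation of~\S\ref{subsec:clifford}, $\Sigma$ is the graph $x_j=\nu M_wx_i$ over the sphere of radius $|p_i|$ in $V_i$. Moreover, $f$ is an injective linear function of $gh$, while $g$ and $h$ are injective linear functions of $x_i$ and $x_j$, respectively. It follows that $T_p\Sigma\subset\mathcal{V}_a$ and $T_p\Sigma\cap\mathcal{V}_{a-1}=0$. Therefore
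\begin{equation}\label{eq:complement}
\mathcal{V}_a=\mathcal{V}_{a-1}\oplus T_p\Sigma.
\end{equation}

Denote by $D_{l,u}$ the component of $\nabla f_u$ in $V_l$, and by $E_l=\frac12\nabla r_l$ the Euler field of $V_l$. Since $f$ is multilinear, $[E_l,D_{l,u}]=-D_{l,u}$, and $[E_l,D_{l',u}]=D_{l',u}$ for $l'\neq l$. Hence
\[
D_{l,u}=\tfrac12\bigl(\nabla f_u-[E_l,\nabla f_u]\bigr)\in\g{g}.
\]
We also have $dr_l(D_{l,u})=2f_u$ and $r_l\,df(D_{l,u})=r_1\cdots r_k\,u$. Consequently, for $u\in w^\perp$ the field
\[
Z_u=r_i(p)D_{i,u}-r_j(p)D_{j,u}\in\g{g}
\]
is tangent to $\Sigma$. Along $\Sigma$, its component in $V_i$ is
\[
r_i(p)\mu M_u^*x_j=r_i(p)\mu\nu M_u^*M_wx_i=-r_i(p)\mu\nu\,J_ux_i.
\]
By~\eqref{eq:basis}, the maps $J_u$ generate the Lie algebra $\g{so}(V_i)$. So every Killing field of the round sphere $\Sigma$ is the restriction of an element of $\g{g}$. The derivatives of those that vanish at $p$ act on $T_p\Sigma$ as $\g{so}(7)$, and hence irreducibly. By~\eqref{eq:complement}, $\mathcal{V}_a/\mathcal{V}_{a-1}$ is an irreducible $\mathcal{R}$-module.
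\end{proof}

\begin{proof}[Proof of Theorem~C]
Suppose that $\F_\beta$ is a product with respect to a non-trivial decomposition $V=W_1\oplus W_2$. By Lemma~\ref{lemma:saturated}, $W_1$ and $W_2$ are sums of some of the $V_i$. Then $f$ vanishes on both, and the leaves they contain are full products of spheres. The leaves in $V^\circ$ would have dimension $7k$ instead of $7(k-1)$. This proves (i).

Suppose that the foliation of a Clifford system $P_0,\dots,P_m$ on $V$ refines $\F_\beta$. The $(+1)$-eigenspace $E$ of $P_0$ has dimension $4k>8$, and $\pi=(1,0,\dots,0)$ on its unit sphere. Hence each $r_i$ is constant on $\Sph(E)$. As $E\cap V_i^\perp\neq0$, all these constants are zero. This contradicts $\sum_ir_i=1$, and proves (ii).

Now suppose that there is a one-parameter group as in (iii), and extend it to the cone $V/\F'$. Let $\sigma'\colon U\to B$ be the Riemannian submersion defined by the principal leaves of $\F'$. By Lemma~\ref{lemma:principal} the group preserves the dense subset $B$, and by the Myers--Steenrod theorem it is generated there by a non-zero Killing field $K$. The functions $r_i$ and $f_u$ descend to smooth functions on $B$ that are invariant under the flow of $K$. So their gradients on $B$ commute with $K$, and their gradients on $U$ project onto these. Hence
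\[
\ker d\sigma'\qquad\text{and}\qquad(d\sigma')^{-1}(\R K)
\]
are invariant distributions on the non-empty open subset of $U\cap V^\circ$ over which $K\neq0$. Both are tangent to the leaves of $\F_\beta$, and their ranks differ by one. This contradicts Proposition~\ref{prop:seven}, and proves (iii).

Finally, $\F_\beta$ is not a join by (i), and it is neither a Clifford nor a composed foliation by (ii). By (iii), it is not an isometric quotient of any foliation other than itself. In particular, it is not homogeneous. So it cannot appear for the first time at any step of a sequence of the operations in~\S\ref{subsec:known} that starts from homogeneous and Clifford foliations.
\end{proof}

\begin{remark}
The foliation $\F_\beta$ does have non-trivial refinements, such as the foliations $\F_a$ in the proof of Proposition~\ref{prop:seven}. The first of them is the join of the octonionic Hopf fibration with a foliation by points. What Theorem~C shows is that the map from the leaf space of such a refinement onto $X_k$ is not given by a group. This contrasts with the quaternionic case. There the analogous level sets are the orbits of $\mathsf{Sp}(1)^{k-1}$ acting by $(x_1q_1^{-1},q_1x_2q_2^{-1},\dots,q_{k-1}x_k)$.
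\end{remark}

\section{Proofs of Theorems~A and~B}\label{sec:proofs}

\begin{proof}[Proof of Theorem~A]
The first two assertions are Propositions~\ref{prop:factorization} and~\ref{prop:inequivalent}. A bracketing of $k\geq2$ letters equals its mirror image if and only if its right factor is the mirror image of its left factor. There are $c_{k/2-1}$ such bracketings if $k$ is even, and none if $k$ is odd. This gives the number of classes.
\end{proof}

For Theorem~B we must recover an orthogonal multiplication from the metric of the leaf space. The first step is to read off the mean curvature of the leaves from the conjugate points of the leaf space. This is a known technique (cf.~\cite{GG88,AR15}), and we include a proof of the version we need.

\begin{lemma}\label{lemma:meancurvature}
Let $\sigma\colon U\to B$ be a proper Riemannian submersion defined on an open subset of a Euclidean space. Let $v\in T_yB$ be the initial velocity of a geodesic defined on all of $\R$, and let $\xi$ be a horizontal lift of $v$. Then, for $t\neq0$, the multiplicity of $1/t$ as an eigenvalue of the shape operator $S_\xi$ of $L=\sigma^{-1}(y)$ is $\dim\ker(d\exp_y)_{tv}$.
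\end{lemma}

\begin{proof}
Identify the normal bundle of $L$ with $L\times T_yB$ by horizontal lifts, and let $e$ be the normal exponential map. The nullity of $de$ at $t\xi$ is $\dim\ker(\Id-tS_\xi)$. For $v'$ near $tv$, the map $e(\cdot,v')$ is obtained by lifting a geodesic horizontally, so it is a diffeomorphism from $L$ onto the fiber over $\exp_y(v')$. Hence $de$ is block triangular, with one invertible diagonal block and the other equal to $(d\exp_y)_{tv}$.
\end{proof}

\begin{proof}[Proof of Theorem~B]
The assertions about $\F_\beta$, its principal leaves and its leaf space were proved in Section~\ref{sec:construction}. We divide the rest of the proof into four steps.
\smallskip

(1) \emph{Congruence of the foliations $\F_\beta$}. Equivalent multiplications clearly give congruent foliations. Conversely, let $Q\in\Or(V)$ take $\F_\beta$ to $\F_\gamma$. By Lemma~\ref{lemma:saturated}, $Q$ permutes the subspaces $V_i$. Thus $f_\gamma\circ Q$ is an orthogonal multiplication, equivalent to $f_\gamma$, and constant on the leaves of $\F_\beta$. On $(\Sph^7)^k$ we then have $f_\gamma\circ Q=A\circ f_\beta$ for some map $A\colon\Sph^7\to\Sph^7$. Setting $x_2=\dots=x_k=1$ shows that $A$ is a linear isometry. So $f_\beta$ and $f_\gamma$ are equivalent.

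It remains to show that any foliation $\F'$ of a unit sphere $\Sph(V')$ with leaf space isometric to $X_k$ is congruent to one of ours. Fix a bracketing $\beta$, and identify both $V/\F_\beta$ and $V'/\F'$ with the cone $C$ over $X_k$. Let $\sigma\colon V\to C$ and $\sigma'\colon V'\to C$ be the projections. Then $\tau(\varphi\circ\sigma')=\varphi\circ\sigma$ defines an isomorphism $\tau$ between the algebras of continuous basic functions of $\F'$ and $\F_\beta$. It preserves the function $|x|^2$ and the degree of positive homogeneity.
\smallskip

(2) \emph{The Laplacians agree}. By Lemma~\ref{lemma:principal} and the Myers--Steenrod theorem, $\sigma'$ is a proper Riemannian submersion over the open dense subset $C^\circ\subset C$. By Lemma~\ref{lemma:submersion}, the hypothesis of Lemma~\ref{lemma:meancurvature} holds for a dense set of vectors $v$ in each tangent space of $C^\circ$. For these vectors, $\operatorname{tr}S_\xi$ depends only on $v$, and it is the same for $\sigma$ and for $\sigma'$. Hence the mean curvature vectors of the fibers of both submersions project to one and the same vector field $H$ on $C^\circ$. For any smooth function $\varphi$ on $C^\circ$ we obtain
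\begin{equation}\label{eq:laplacians}
\Delta(\varphi\circ\sigma)=(\Delta\varphi-H\varphi)\circ\sigma,\qquad
\Delta(\varphi\circ\sigma')=(\Delta\varphi-H\varphi)\circ\sigma'.
\end{equation}
Since $\sigma'$ is open, it follows by continuity that the Laplacian of an $\F'$-basic polynomial is again basic.
\smallskip

(3) \emph{The basic harmonic polynomials agree}. Let $\mathcal{H}_d$ and $\mathcal{H}'_d$ be the spaces of basic harmonic homogeneous polynomials of degree $d$ for $\F_\beta$ and $\F'$, respectively. If $h\in\mathcal{H}'_d$, then $\tau h$ is continuous on $V$, and harmonic on $V^\circ$ by~\eqref{eq:laplacians}. A finite union of subspaces of codimension $8$ is removable for locally bounded harmonic functions. So $\tau h$ is harmonic on $V$ and, being homogeneous, it is a polynomial. Thus $\tau\mathcal{H}'_d\subset\mathcal{H}_d$.

The homogeneous components of a basic polynomial are basic. The harmonic projection of a homogeneous polynomial $h$ is a linear combination of the polynomials $|x|^{2j}\Delta^jh$. So, by step (2) and induction on the degree, every $\F'$-basic polynomial agrees on $\Sph(V')$ with an element of $\bigoplus_d\mathcal{H}'_d$. By Theorem~\ref{th:LR} and the Stone--Weierstrass theorem, this space is dense in the continuous functions on $X_k$.

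Now let $h\in\mathcal{H}_d$ be orthogonal to $\tau\mathcal{H}'_d$ in $L^2(\Sph(V))$. Spherical harmonics of different degrees are orthogonal, so $h$ is orthogonal to $\tau\mathcal{H}'_e$ for every $e$. By density, $h=0$. Therefore $\tau\mathcal{H}'_d=\mathcal{H}_d$ for all $d$.
\smallskip

(4) \emph{Recovering the multiplication}. The polynomials $r_i-|x|^2/k$ and $f_u$ are basic and harmonic. By step (3), each $r_i'=\tau^{-1}r_i$ is a quadratic form $\langle\Pi_ix,x\rangle$ on $V'$, with $\Pi_i$ symmetric, and $f'=\tau^{-1}f$ is a polynomial map $V'\to\Oct$. As $\sigma$ and $\sigma'$ are Riemannian submersions over $C^\circ$ that satisfy~\eqref{eq:laplacians}, the following identities pass from $V$ to a dense subset of $V'$, and then to all of $V'$:
\[
\sum_ir_i'=|x|^2,\quad|\nabla r_i'|^2=4r_i',\quad\Delta r_i'=16,\quad
df'(\nabla r_i')=2f',\quad|f'|^2=r_1'\cdots r_k'.
\]
The first three say that the $\Pi_i$ are the projections associated with an orthogonal decomposition $V'=V_1'\oplus\dots\oplus V_k'$ into subspaces of dimension $8$. The fourth one says that $f'$ is homogeneous of degree one in each summand, so it is multilinear. By the last one, $f'$ is an orthogonal multiplication.

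Since $r_1,\dots,r_k$ and $f$ separate the points of $C$, the leaves of $\F'$ are the level sets of $(r_1',\dots,r_k',f')$. By Theorem~A, $f'$ is equivalent to some $f_\gamma$, and hence $\F'$ is congruent to $\F_\gamma$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AR15} M.~M. Alexandrino, M.~Radeschi, Isometries between leaf spaces, \emph{Geom. Dedicata} \textbf{174} (2015), 193--201.

\bibitem{BO97} P.~Baird, Y.-L. Ou, Harmonic maps and morphisms from multilinear norm-preserving mappings, \emph{Internat. J. Math.} \textbf{8} (1997), 187--211.

\bibitem{Ch20} Q.-S. Chi, Isoparametric hypersurfaces with four principal curvatures, IV, \emph{J. Differential Geom.} \textbf{115} (2020), 225--301.

\bibitem{DDR21} J.~C. D\'iaz-Ramos, M.~Dom\'inguez-V\'azquez, A.~Rodr\'iguez-V\'azquez, Homogeneous and inhomogeneous isoparametric hypersurfaces in rank one symmetric spaces, \emph{J. Reine Angew. Math.} \textbf{779} (2021), 189--222; arXiv:2005.09314.

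\bibitem{DK24} M.~Dom\'inguez-V\'azquez, A.~Kollross, On isoparametric foliations of complex and quaternionic projective spaces, arXiv:2409.06032.

\bibitem{DMR26} M.~Dom\'inguez-V\'azquez, R.~A.~E. Mendes, M.~Radeschi, Polar foliations on the Cayley plane, arXiv:2611.11638.

\bibitem{FKM81} D.~Ferus, H.~Karcher, H.~F. M\"unzner, Cliffordalgebren und neue isoparametrische Hyperfl\"achen, \emph{Math. Z.} \textbf{177} (1981), 479--502.

\bibitem{GR16} C.~Gorodski, M.~Radeschi, On homogeneous composed Clifford foliations, \emph{M\"unster J. Math.} \textbf{9} (2016), 35--50.

\bibitem{GG88} D.~Gromoll, K.~Grove, The low-dimensional metric foliations of Euclidean spheres, \emph{J. Differential Geom.} \textbf{28} (1988), 143--156.

\bibitem{Ha90} F.~R. Harvey, \emph{Spinors and calibrations}, Academic Press, Boston, 1990.

\bibitem{Kr08} D.~S. Krotov, On reducibility of $n$-ary quasigroups, \emph{Discrete Math.} \textbf{308} (2008), 5289--5297.

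\bibitem{LR18} A.~Lytchak, M.~Radeschi, Algebraic nature of singular Riemannian foliations in spheres, \emph{J. Reine Angew. Math.} \textbf{744} (2018), 265--273.

\bibitem{LW16} A.~Lytchak, B.~Wilking, Riemannian foliations of spheres, \emph{Geom. Topol.} \textbf{20} (2016), 1257--1274.

\bibitem{Mc83} K.~McCrimmon, Quadratic forms permitting triple composition, \emph{Trans. Amer. Math. Soc.} \textbf{275} (1983), 107--130.

\bibitem{MR20a} R.~A.~E. Mendes, M.~Radeschi, Singular Riemannian foliations and their quadratic basic polynomials, \emph{Transform. Groups} \textbf{25} (2020), 251--277.

\bibitem{MR20b} R.~A.~E. Mendes, M.~Radeschi, Laplacian algebras, manifold submetries, and the Inverse Invariant Theory Problem, \emph{Geom. Funct. Anal.} \textbf{30} (2020), 536--573.

\bibitem{MR23} R.~A.~E. Mendes, M.~Radeschi, Maximality of Laplacian algebras, with applications to Invariant Theory, \emph{Ann. Mat. Pura Appl.} \textbf{202} (2023), 1011--1031.

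\bibitem{Mo88} P.~Molino, \emph{Riemannian foliations}, Progress in Mathematics 73, Birkh\"auser, Boston, 1988.

\bibitem{Ra14} M.~Radeschi, Clifford algebras and new singular Riemannian foliations in spheres, \emph{Geom. Funct. Anal.} \textbf{24} (2014), 1660--1682.

\bibitem{Th91} G.~Thorbergsson, Isoparametric foliations and their buildings, \emph{Ann. of Math.} \textbf{133} (1991), 429--446.

\bibitem{Wi01} B.~Wilking, Index parity of closed geodesics and rigidity of Hopf fibrations, \emph{Invent. Math.} \textbf{144} (2001), 281--295.

\end{thebibliography}

\end{document}
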